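\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\X}{\mathfrak X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Rank-level duality for orthogonal groups]{Rank-level duality and strange duality for orthogonal groups in every genus}
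\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B67, 14H60; Secondary 32G34, 81T40}

\begin{abstract}
A theta characteristic on a curve determines a Pfaffian pairing between the generalized theta functions of $\SO(m)$ at level $n$ and those of $\SO(n)$ at level $m$. We prove that it is perfect for all $m,n\ge3$, all smooth curves and all theta characteristics. This is a case of a rank-level duality with marked points, which allows spin weights and contains S.~Mukhopadhyay's theorem for odd orthogonal Lie algebras in genus $0$. The main step is to show that products of level one conformal blocks generate all conformal blocks of $\so(m)$ at level $n$. The result contradicts a non-isomorphism statement of Mukhopadhyay and Wentworth.
\end{abstract}
\maketitle

\section{Introduction}

The exterior algebra of $\C^m\otimes\C^n$ matches representations of $\operatorname{GL}_m$ with representations of $\operatorname{GL}_n$ by transposing Young diagrams. Rank-level duality is the counterpart of this fact for conformal blocks. T.~Nakanishi and A.~Tsuchiya \cite{NT} proved it for special linear Lie algebras on $\mathbb P^1$. Its geometric form, strange duality, was proved in every genus by P.~Belkale \cite{Bel1,Bel2} and by A.~Marian and D.~Oprea \cite{MO}. The symplectic case is due to T.~Abe \cite{A}, with a contribution of Belkale \cite{Bel3}.

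For orthogonal Lie algebras, S.~Mukhopadhyay \cite{M} proved a duality between $\so(m)$ at level $n$ and $\so(n)$ at level $m$ when the curve is $\mathbb P^1$, the integers $m,n\ge7$ are odd, and the weights are tensor weights. Mukhopadhyay and R.~Wentworth \cite{MW}, again for odd $m$ and $n$, proved an injectivity statement on $\mathbb P^1$ with two spin weights. They also defined strange duality maps in higher genus and proved the equality of total dimensions conjectured by Oxbury and Wilson. The cases $n=1$ and $n=2$ without marked points are treated in \cite{PR,Bel3,MW} and \cite{B2}. In physics, a duality for all $m$ and $n$ is formulated in \cite{ABHS} as an equivalence of spin Chern--Simons theories.

Throughout, $m,n\ge3$ are integers of arbitrary parity, and $C$ is a smooth complex projective curve of any genus $g\geq 0$. Let $\cM_{\SO(m)}$ be the stack of $\SO(m)$-bundles on $C$, with both of its components. A theta characteristic $\kappa$ defines a Pfaffian line bundle $\cP_\kappa$ on $\cM_{\SO(m)}$ with a canonical section \cite{LS,BD}. The tensor product map $\cM_{\SO(m)}\times\cM_{\SO(n)}\to\cM_{\SO(mn)}$ pulls $\cP_\kappa$ back to $\cP_\kappa^{n}\boxtimes\cP_\kappa^{m}$.

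\begin{theorem}\label{SD}
For every $\kappa$, the pull-back of the Pfaffian section gives an isomorphism
$$H^0(\cM_{\SO(m)},\cP_\kappa^{n})^*\xrightarrow{\ \sim\ }H^0(\cM_{\SO(n)},\cP_\kappa^{m}).$$
\end{theorem}

Let $\mathcal Y_{r,s}$ be the set of Young diagrams with at most $r$ rows and $s$ columns. Let $\sigma$ be the diagram automorphism exchanging the first two nodes of the affine Dynkin diagram. We write $\cV^\dagger$ for conformal blocks and $\cV$ for their duals.

\begin{theorem}\label{odd}
Let $m=2r+1$, $n=2s+1$ and $\vec\lambda\in\mathcal Y_{r,s}^k$. Let $\X$ be a smooth curve of any genus with $k+1$ marked points. The sum of the Pfaffian pairings over all theta characteristics gives an isomorphism
$$\bigoplus_{a=0,1}\cV_{\vec\lambda,\sigma^a(0)}(\X,\so(m),n)\ \simeq\ \bigoplus_{b=0,1}\cV^\dagger_{\vec\lambda^T,\sigma^b(0)}(\X,\so(n),m).$$
\end{theorem}

In genus $0$, the summands $a$ and $b$ are paired only when $a+b+\sum|\lambda_i|$ is even, and we recover the three statements of \cite[Theorem 1.1]{M}. Both theorems follow from Theorem \ref{duality}. That theorem is a duality on any pointed curve, for all $m$ and $n$, and for all weights that occur in the spin modules of $\wh{\so}(mn)$. Spin weights of $\so(m)$ occur there exactly when $n$ is odd. The next result, on which everything rests, has no restriction on the weights.

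\begin{theorem}\label{span}
On any smooth pointed curve, and for any weights, the conformal blocks of $\so(m)$ at level $n$ are spanned by product blocks \textup{(}Definition \ref{product}\textup{)}. They are also spanned by Pfaffian blocks \textup{(}Section \ref{pfblocks}\textup{)}.
\end{theorem}

\begin{remark}
Theorem \ref{SD}, and Theorem \ref{odd} with $k=0$, contradict \cite[Theorem 1.10]{MW} (numbering of the arXiv version). It is asserted there, for odd $m$ and $n$, that these maps are not always isomorphisms. The argument uses a degeneration and an explicit calculation with spin weights. I believe the assertion is incorrect, but I have not located the faulty step in that calculation. One sign to which such a calculation is sensitive is given by Lemma \ref{signs}: for odd $m$ and $n$, the operators realizing the two diagram automorphisms anticommute. No result of \cite{MW} is used below. The unequal dimensions found in \cite{MW} for spin weights on $\mathbb P^1$ do not conflict with our results. They compare single irreducible modules, whereas Theorem \ref{duality} compares modules of disconnected loop groups.
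\end{remark}

The proof has the following steps. Its outline (flatness, degeneration, three point cases) is that of \cite{NT,A,BP,M}.

\subsubsection*{Reduction to spanning} The statement is symmetric in $m$ and $n$, so it suffices to show that Pfaffians span one side. No comparison of dimensions at level $n$ is needed. We first allow all orthogonal bundles of rank $n$, and discard those of nontrivial determinant at the end.

\subsubsection*{Flatness} The span of the product blocks is preserved by the KZ/Hitchin/WZW connection. This is a variant of Belkale's argument \cite{Bel2}.

\subsubsection*{Degeneration} The orthogonal loop group of rank $n$ is dense in the commutant of $\wh{\so}(m)$ on a spin module. Regluing the rank $n$ bundle at a node therefore isolates any one summand in the factorization.

\subsubsection*{Minimal cases} The remaining three point blocks are Cartan products of blocks of levels one and two.

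\section{Basic definitions in the theory of conformal blocks}

\subsection{Weights}
Let $W=\C^m$ with a nondegenerate symmetric form, and let $\g=\so(W)$ with the invariant form $\frac12\operatorname{tr}(XY)$. Choose a basis $w_{\pm a}$ ($1\le a\le m/2$) of weights $\pm\e_a$, together with $w_0$ if $m$ is odd. Let $P_\ell$ be the set of dominant integral weights with $\lambda_1+|\lambda_2|\le\ell$, where $\lambda_2=0$ if $m=3$. Thus level $\ell$ means level $2\ell$ for $\mathfrak{sl}_2$ if $m=3$, and level $(\ell,\ell)$ for $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ if $m=4$. A weight is a \emph{tensor} weight if its coordinates are integers, and a \emph{spin} weight otherwise. We write $V_\lambda\subset\cH_\lambda$ for the irreducible modules of $\g$ and $\gh$, and $\lambda^\dagger$ for the dual weight.

The set $P_1$ consists of $0$, $\e_1$ and the highest weights of the spin or half-spin modules. Put $\varpi_k=\e_1+\dots+\e_k$, so that $V_{\varpi_k}=\bigwedge^kW$ for $k<m/2$. Expanding in affine fundamental weights, we can write every $\lambda\in P_\ell$ as
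\begin{equation}\label{decomp}
\lambda=\Lambda_1+\dots+\Lambda_a+\varpi_{k_1}+\dots+\varpi_{k_b},\qquad \Lambda_j\in P_1,\quad 2\le k_i<m/2,\quad a+2b=\ell .
\end{equation}
Each $V_{\varpi_k}$ occurs in a product of two spin or half-spin modules. Hence $V_\lambda$ occurs in $V_{\Lambda_1}\otimes\dots\otimes V_{\Lambda_\ell}$ for suitable $\Lambda_j\in P_1$. By complete reducibility, any such inclusion extends to $\cH_\lambda\subset\bigotimes_j\cH_{\Lambda_j}$.

\subsection{Conformal blocks}
Let $\X=(C,\Sigma)$ be a curve, possibly nodal or disconnected, with a finite set of smooth points meeting every irreducible component. Choose coordinates $\xi_p$ at these points. Put $C^\circ=C\setminus\Sigma$ and $\g(\X)=\g\otimes\cO(C^\circ)$. Let $\gh_\Sigma$ be the sum of the affine Lie algebras at the points of $\Sigma$. For $\vec\lambda\in P_\ell^\Sigma$, the space $\cV^\dagger_{\vec\lambda}(\X)$ consists of the $\g(\X)$-invariant linear forms on $\cH_{\vec\lambda}=\bigotimes_p\cH_{\lambda_p}$.

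We use the following facts from \cite{TUY}; see also \cite{B1}.
\begin{enumerate}
\item Adding a point of weight $0$ does not change $\cV^\dagger$ (propagation of vacua). We add such points whenever stability requires it.
\item In families, conformal blocks form vector bundles compatible with base change. Over families of smooth curves these carry a projective connection.
\item Let $\X_0$ have one node, with normalization $\widetilde\X$. Let $\gamma_\nu\in V_\nu\otimes V_{\nu^\dagger}$ be the canonical tensor. The maps $\phi\mapsto\phi(\,\cdot\otimes\gamma_\nu)$ give an isomorphism $\bigoplus_\nu\cV^\dagger_{\vec\lambda,\nu,\nu^\dagger}(\widetilde\X)\simeq\cV^\dagger_{\vec\lambda}(\X_0)$.
\item Let $\widetilde\gamma_\nu=\sum_{d\ge0}\gamma_\nu(d)t^d$, where $\gamma_\nu(d)$ is the canonical tensor in degree $d$ of $\cH_\nu\otimes\cH_{\nu^\dagger}$. The maps $s_\nu(\phi)=\phi(\,\cdot\otimes\widetilde\gamma_\nu)$ identify $\bigoplus_\nu\cV^\dagger_{\vec\lambda,\nu,\nu^\dagger}(\widetilde\X)[[t]]$ with the blocks of the standard smoothing of $\X_0$ over $\C[[t]]$.
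\item On $\mathbb P^1$, a block is determined by its restriction to $\bigotimes_pV_{\lambda_p}$.
\end{enumerate}

\begin{definition}\label{product}
Let $\Sigma'\supset\Sigma$ be a finite set of smooth points, and extend $\vec\lambda\in P^\Sigma_\ell$ by zero to $\Sigma'$. Take level one blocks $\psi_j\in\cV^\dagger_{\vec\Lambda^j}(C,\Sigma')$ for $1\le j\le\ell$, and a $\gh_{\Sigma'}$-linear map $\iota:\cH_{\vec\lambda}\to\bigotimes_j\cH_{\vec\Lambda^j}$. Then $(\psi_1\otimes\dots\otimes\psi_\ell)\circ\iota$ defines an element of $\cV^\dagger_{\vec\lambda}(\X)$. We call it a \emph{product block}, supported on $\Sigma'$.
\end{definition}

By propagation of vacua, the support can always be enlarged.

\section{Spin modules and branching rules}

\subsection{Spin modules}
A \emph{local space} is a finite dimensional vector space $F$ over $K=\C((\xi))$ with a nondegenerate symmetric form $q$ valued in $K\,d\xi$. It has an orthogonal basis in which each $q(f,f)$ is $d\xi$ or $d\xi/\xi$. We call $Kf$ an \emph{NS line} or an \emph{R line} accordingly, and give $\xi^kf$ the degree $k+\frac12$ or $k$. We call $F$ \emph{ramified} if the number of R lines is odd. Two lines of the same kind span a hyperbolic plane. So $F$ is determined up to isometry by its rank and by whether it is ramified.

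Let $(F_p)_{p\in\Sigma}$ be local spaces of a common rank, an even number of which are ramified. Equip $\mathbb W=\bigoplus_pW\otimes F_p$ with the form given by the sum of residues. A \emph{lattice} in $\mathbb W$ is an open linearly compact subspace. We recall some standard facts (see \cite[\S4.2]{BD}, \cite[Chapter 12]{PS} and \cite{F}).

The Clifford algebra of $\mathbb W$ has a unique irreducible module $\cF$ in which every vector is killed by some lattice. This module is $\Z/2$-graded, and ``homogeneous'' refers to this grading. Orthogonal sums give graded tensor products of modules. For an isotropic lattice $M$, the space $\cF^M$ of vectors killed by $M$ is the spin module of $M^\perp/M$.

The algebra $\gh_\Sigma$ acts on $\cF$ by quadratic operators, at level equal to the rank of $F_p$. An NS line contributes $\cH_0\oplus\cH_{\e_1}$. For even $m$, an R line contributes the sum of the two half-spin modules of level one. For odd $m$, two R lines contribute two copies of the tensor square of the spin module of level one.

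A continuous isometry $h$ of $\mathbb W$ has a \emph{lift} to $\cF$, unique up to a scalar. This is a homogeneous operator $\hat h$, of parity $|h|$, with $\hat h\psi=(-1)^{|h|}h(\psi)\hat h$ for $\psi\in\mathbb W$. If $h$ preserves an isotropic lattice $M$ and is trivial on $M^\perp/M$, then $\hat h$ is a scalar on $\cF^M$. So each vector of $\cF$ is fixed up to a scalar by all $h$ close enough to $1$.

\subsection{The commutant}
Now let the $F_p$ have rank $n$. Let $\wh H$ be the group of all lifts of elements of $H=\prod_p\operatorname O(F_p)$, and write $\C[\wh H]$ for its linear span. The group $\wh H$ commutes with $\gh_\Sigma$, because the commutators are scalars and $\gh_\Sigma$ is perfect.

A central extension $\wh{\mathfrak h}$ of $\bigoplus_p\so(F_p)$ also acts on $\cF$. Since $n\ge3$, it is generated by elements $f\wedge f'$ with $f$ isotropic and $f'\perp f$. These act locally nilpotently, and their exponentials lie in $\wh H$. Hence $\wh H$-stable subspaces and $\wh H$-linear maps are also $\wh{\mathfrak h}$-stable and $\wh{\mathfrak h}$-linear.

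Fix orthogonal bases of the $F_p$ as above. They define an energy operator $L_0$ on $\cF$, which is lowered by $k$ by any element of $\mathbb W$ of degree $k$. The embedding $\so(m)\oplus\so(n)\subset\so(mn)$ is conformal. In terms of the Sugawara construction, twisted when both kinds of lines occur, this says \cite{GNO,KW}
\begin{equation}\label{sug}
2(m+n-2)L_0=\Omega+\Omega'+c .
\end{equation}
Here $c$ is a constant, and
$$\Omega=\sum_{p,i}\Big(X_i(0)^2+2\sum_{k>0}X_i(-k)X_i(k)\Big),$$
where $X_i$ is an orthonormal basis of $\g$. The operator $\Omega'$ is the same expression for $\wh{\mathfrak h}$, with $k\in\frac12\Z$. All these representations are unitary.

Let $N_{\vec\lambda}\subset\cF$ be the space of $\gh_\Sigma$-highest weight vectors of weight $\vec\lambda$. Then $\cF=\bigoplus\cH_{\vec\lambda}\otimes N_{\vec\lambda}$, and $\Omega$ acts on $N_{\vec\lambda}$ by $c(\vec\lambda)=\sum_p(\lambda_p,\lambda_p+2\rho)$.

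The following is a form of K.~Hasegawa's reciprocity theorem \cite{H}. We give a proof because we need ramified spaces and the disconnected group. Step I is Kostant's Casimir argument \cite{Ko}; compare \cite{CKMP} for the affine setting.

\begin{proposition}\label{howe}
For $\vec\lambda\in P_n^\Sigma$, the space $N_{\vec\lambda}$ is nonzero if and only if $\lambda_p$ is a spin weight exactly at the ramified points. The nonzero $N_{\vec\lambda}$ are irreducible and pairwise non-isomorphic $\wh H$-modules.
\end{proposition}

\begin{proof}
\emph{Step I: joint highest weight vectors.} Choose bases with at most one R line at each point. Replace the NS vectors by $f_{\pm1},\dots,f_{\pm s}$ with $q(f_i,f_{-i})=d\xi$, and at most one further vector $f_0$; here $s$ depends on $p$. Take weights for the diagonal Cartan subalgebra of the degree zero part of $\gh_\Sigma\oplus\wh{\mathfrak h}$, and let $\varrho$ be the Weyl vector of that part.

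Let $u$ have weight $\beta$ and be an eigenvector of $L_0$. By \eqref{sug} and unitarity,
$$2(m+n-2)L_0(u)\ge(\beta,\beta+2\varrho)+c,$$
with equality if $u$ is a highest weight vector for $\gh_\Sigma\oplus\wh{\mathfrak h}$. Let $v\in N_{\vec\lambda}$ be such a joint highest weight vector, of weight $\alpha$. View $z=(\alpha+\varrho)/(m+n-2)$ as an element of the Cartan subalgebra, and put $E=L_0-z$. The inequality gives
$$2(m+n-2)\big(E(u)-E(v)\big)\ge|\beta-\alpha|^2 .$$
So $v$ minimizes $E$, and every minimizer has weight $\alpha$.

Call the basis vectors $w_a\otimes\xi^kf$ of $\mathbb W$ \emph{modes}. A mode of degree $d$ and weight $\beta$ lowers $E$ by its \emph{height} $d+\beta(z)$. Modes of positive height kill $v$. No mode of nonzero weight has height zero, since otherwise it or its dual mode would send $v$ to a minimizer of another weight.

\emph{Step II: irreducibility.} We can perturb $z$ without changing the sign of any height. Let $y=(y_1,\dots,y_s)$ be the component of $z$ in $\so(F_p)$. The isometries that permute the $f_{\pm i}$, or multiply $f_{\pm i}$ by $\xi^{\pm1}$, act on $y$ by signed permutations and integral translations. After replacing $v$ by a translate $\hat hv$, we may therefore suppose that $\frac12>y_1>\dots>y_s>0$ at every point.

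The numbers $\deg(\xi^kf)+\operatorname{wt}(f)(y)$ are then distinct, and they order the basis vectors $\xi^kf$ of $F_p$ in a way that does not depend on $y$. For $a>0$, the vectors $\xi^kf$ for which $w_a\otimes\xi^kf$ has positive height form a final segment in this order. Enlarging the segment by one element raises the $a$-th coordinate of $\lambda_p$ by one. So $\lambda_p$ determines this segment. It determines the segment for $w_{-a}$ by duality, and the segment for $w_0$ is fixed. Hence $\hat hv\in\cF^M$ for an isotropic lattice $M$ that depends only on $\vec\lambda$.

If $m$ is even, then $M^\perp=M$. If $m$ is odd, then $M^\perp/M$ has a basis of degree zero modes $\zeta_p=w_0\otimes f$, one for each R line $Kf$. The reflection of $F_p$ in this line preserves $M$, and its lift acts on $\cF^M$ as a multiple of $\zeta_p$. In both cases $\cF^M$ is irreducible under a subgroup of $\wh H$.

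A nonzero $\wh H$-stable subspace of $N_{\vec\lambda}$ contains a joint highest weight vector, so it contains $\cF^M$. It then contains all joint highest weight vectors in $N_{\vec\lambda}$. These generate $N_{\vec\lambda}$ over $\wh{\mathfrak h}$, so $N_{\vec\lambda}$ is irreducible.

\emph{Step III: occurrence and non-isomorphism.} The condition on $\vec\lambda$ is necessary, by the description of $\cF$ at level one. Assume it holds, and write each $\lambda_p$ as in \eqref{decomp}. Choose a new basis of $F_p$ with an NS line for each summand $0$ or $\e_1$, an R line for each spin summand, and two NS lines for each summand $\varpi_k$.

Define $\cF^\#\subset\cF$ by the following conditions, one for each summand.
\begin{itemize}
\item For an NS line, or an R line when $m$ is even, the lift of $-1$ on that line is the parity operator of its factor of $\cF$. We require the eigenvalue that selects the given $\cH_{\Lambda_j}$.
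\item For a pair of NS lines, we require weight $k$ under the constant rotations $\SO(2)$. The part of lowest energy in this weight space is $\bigwedge^kW$.
\end{itemize}
So $\cF^\#$ is a joint eigenspace of elements of $\wh H$. Its subspace $T$ of lowest energy is killed by the positive part of $\gh_\Sigma$. As a $\g^\Sigma$-module, $T$ is a sum of copies of the tensor product of the modules $V_{\Lambda_j}$ and $V_{\varpi_{k_i}}$. Hence all weights of $T$ are at most $\vec\lambda$, and $T$ contains a nonzero $v\in N_{\vec\lambda}$.

Let $\theta:N_{\vec\lambda}\to N_{\vec\lambda'}$ be an $\wh H$-isomorphism. Then $\theta v\in\cF^\#$, and $\Omega'$ has the same eigenvalue on $v$ and $\theta v$. Since $v$ has lowest energy in $\cF^\#$, equation \eqref{sug} gives $c(\vec\lambda')\ge c(\vec\lambda)$. By symmetry, equality holds. Therefore $\theta v\in T$, and $\vec\lambda'\le\vec\lambda$. By symmetry again, $\vec\lambda'=\vec\lambda$.
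\end{proof}

The spaces $N_{\vec\lambda}$ have countable dimension, so Schur's lemma applies to them. The Jacobson density theorem gives the following.

\begin{corollary}\label{dense}
If $\cK\subset\cF$ is a $\gh_\Sigma$-submodule of finite length, then every $\gh_\Sigma$-linear map $\cK\to\cF$ is the restriction of an element of $\C[\wh H]$.
\end{corollary}

\section{The rank-level duality map}

\subsection{Pfaffian blocks}\label{pfblocks}
Let $C$ be smooth. Let $F$ be a vector bundle on $C^\circ$ with a nondegenerate symmetric form valued in the canonical bundle $\omega$. Its completions $F_p$ are local spaces. An even number of them are ramified, because a rational differential has even degree.

By the residue theorem and Serre duality, $W\otimes F(C^\circ)$ is a discrete cocompact Lagrangian subspace of $\mathbb W$. So it annihilates a nonzero linear form $\Psi_F$ on $\cF$, which is homogeneous and unique up to a scalar \cite[\S4.2]{BD}. Uniqueness implies the following, up to scalars.
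\begin{enumerate}
\item[(P1)] $\Psi_F$ is invariant under the perfect Lie algebra $\g(\X)$.
\item[(P2)] $\Psi_{F\oplus F'}=\Psi_F\otimes\Psi_{F'}$.
\item[(P3)] Add a point $x\in C^\circ$ to $\Sigma$, and insert there the vector killed by $W\otimes F(\wh\cO_x)$. The form for $\Sigma\cup\{x\}$ then restricts to the form for $\Sigma$.
\end{enumerate}
A \emph{Pfaffian block} is a conformal block $\Psi_F\circ\iota$, where $\iota:\cH_{\vec\lambda}\to\cF$ is $\gh_\Sigma$-linear. Its level is the rank of $F$.

For one marked point, the next lemma is the linear independence of Pfaffian sections, as in \cite{PR,Bel3,MW}.

\begin{lemma}\label{levelone}
On a smooth pointed curve, the blocks of level one are spanned by Pfaffian blocks.
\end{lemma}

\begin{proof}
We may assume that $C$ is connected. A nonzero block has an even number $2d$ of spin weights. Fix R lines $F_p$ at those points and NS lines at the others. Then $\cH_{\vec\lambda}$ is a summand of $\cF$, so it suffices to consider the invariant forms on $\cF$.

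For even $m$, the Verlinde formula gives $4^g$ blocks if the sum of the weights is in the root lattice, and none otherwise. For odd $m$ it gives $2^{2g+d-1}$ blocks if $d>0$. If $d=0$ it gives $2^{g-1}(2^g+(-1)^a)$, where $a$ is the number of weights $\e_1$. Summing over the summands of $\cF$, we find in every case that the invariant forms on $\cF$ have dimension $2^{2g+|\Sigma|-1}$.

This is also the number of isomorphism classes of square roots $\kappa$ of $\omega$ on $C^\circ$ equipped with isometries $\kappa_p\simeq F_p$. Each class $\alpha$ gives a subspace $U_\alpha=\kappa(C^\circ)\subset\bigoplus F_p$ and a form $\Psi_\alpha$. Distinct $U_\alpha$ meet in $0$, since a common nonzero section would define an isomorphism.

Fix $\alpha$ and a nonzero isotropic $w\in W$. Choose $u_\beta\in U_\beta$, for $\beta\ne\alpha$, linearly independent modulo $U_\alpha$. The operators $w\otimes u_\beta$ anticommute, so their product annihilates every $\Psi_\beta$ with $\beta\ne\alpha$. It does not annihilate $\Psi_\alpha$: multiplying further by dual elements of the Lagrangian $W\otimes U_\alpha$ recovers $\pm\Psi_\alpha$. So the $\Psi_\alpha$ are linearly independent, and form a basis.
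\end{proof}

\begin{corollary}\label{prodpf}
On a smooth pointed curve, every product block of level $n$ is a linear combination of Pfaffian blocks.
\end{corollary}

\begin{proof}
By Lemma \ref{levelone} and (P2), a product block supported on $\Sigma'$ is a combination of blocks $\Psi_F\circ\iota$ with $F$ defined on $C\setminus\Sigma'$. At $x\in\Sigma'\setminus\Sigma$ the weight is $0$, so $F_x$ is unramified. By Proposition \ref{howe}, the space $N_0$ at $x$ is spanned by vectors killed by $W\otimes M$, where $M\subset F_x$ is a self-dual $\wh\cO_x$-lattice. Each such $M$ extends $F$ over $x$, and (P3) applies.
\end{proof}

\subsection{The duality theorem}\label{setup}
Let $C$ be smooth and connected, and let $W'=\C^n$ with a nondegenerate symmetric form. Let $\kappa$ be any line bundle on $C^\circ$ with an isomorphism $\kappa^2\simeq\omega$. Take $F=W'\otimes\kappa$, and write $\Psi_\kappa$ for $\Psi_F$. The space $\mathbb W=\bigoplus_pW\otimes W'\otimes\kappa_p$ is symmetric in $W$ and $W'$. With $K_p=\C((\xi_p))$, put
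$$G=\prod_p\SO(W)(K_p),\qquad \Gamma=\SO(W)(\cO(C^\circ))\subset G,$$
and define $G'$ and $\Gamma'$ in the same way from $W'$. Let $\wh G$ and $\wh G'$ be the groups of lifts. Each element of $\Gamma$ or $\Gamma'$ has a unique lift fixing $\Psi_\kappa$. This lift is even, and we let $\Gamma$ and $\Gamma'$ act through these lifts.

Let $v\in\cF$ be homogeneous, and put $\cK=\C[\wh G]v$ and $\cK'=\C[\wh G']v$. By Lemma \ref{signs}, elements $x\in\wh G$ and $x'\in\wh G'$ supercommute. Since $\Psi_\kappa$ and $v$ are homogeneous, $\Psi_\kappa(xx'v)$ vanishes unless $|x|+|x'|$ has a fixed value $e$. Hence
\begin{equation}\label{pair}
B(xv,x'v):=\Psi_\kappa(xx'v)=(-1)^{(e+1)|x'|}\,\Psi_\kappa(x'xv).
\end{equation}
These two expressions show that $B$ is a well-defined bilinear form on $\cK\times\cK'$, and that it descends to the coinvariants $\cK_\Gamma\times\cK'_{\Gamma'}$.

\begin{theorem}\label{duality}
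For all $m,n\ge3$, and all $C$, $\Sigma$, $\kappa$ and $v$ as above, $B$ is a perfect pairing between the finite dimensional spaces $\cK_\Gamma$ and $\cK'_{\Gamma'}$.
\end{theorem}

\section{Sewing and compatibility under factorization}

In this section and the next, the level is $n$ unless we say otherwise.

\begin{lemma}\label{flat}
Suppose that product blocks supported on $\Sigma'$ span $\cV^\dagger_{\vec\lambda}(\X)$ for one connected pointed curve, smooth or nodal. Then they do so for every smooth pointed curve of the same genus, with any choice of the $|\Sigma'\setminus\Sigma|$ auxiliary points.
\end{lemma}

\begin{proof}
In a family, let $\mathcal U$ be the subsheaf generated by the product blocks formed from local sections $\psi_j$ of the bundles of level one blocks. By base change, its image in each fiber is the span of the product blocks of that fiber. So spanning is an open condition, and we may assume that the given curve is smooth.

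Consider a family of smooth curves over a smooth connected base. Up to a scalar function, the connection along a vector field is the derivative corrected by a Sugawara operator. This operator belongs to a formal vector field at the marked points, which is the same for all levels. On $\bigotimes_j\cH_{\vec\Lambda^j}$, let $D$ be the sum of the $n$ operators of level one minus the operator of level $n$. Then $D$ commutes with $\gh_{\Sigma'}$ \cite{GKO}.

The covariant derivative of $(\bigotimes\psi_j)\circ\iota$ is therefore a sum of three kinds of terms: a multiple of the block itself, terms in which one $\psi_j$ is replaced by its covariant derivative, and a term in which $\iota$ is replaced by $\pm D\iota$. All of these lie in $\mathcal U$. A coherent subsheaf preserved by a projective connection is a subbundle. The lemma follows because the moduli space of smooth pointed curves is connected.
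\end{proof}

Let $\mathrm S(g;\vec\lambda)$ be the statement that product blocks span $\cV^\dagger_{\vec\lambda}$ on smooth curves of genus $g$.

\begin{proposition}\label{glue}
Let $\X_0$ have one node. If product blocks span $\cV^\dagger_{\vec\lambda,\nu,\nu^\dagger}(\widetilde\X)$ for every $\nu\in P_n$, then they span $\cV^\dagger_{\vec\lambda}(\X_0)$.
\end{proposition}

\begin{proof}
Let $q'$ and $q''$ be the points over the node. By factorization and Corollary \ref{prodpf}, the space $\cV^\dagger_{\vec\lambda}(\X_0)$ is spanned by forms
$$u\longmapsto\Psi_F\big(\iota_1(u)\otimes\iota_2(\gamma_\nu)\big).$$
Here $F$ is a bundle on the punctured normalization. The spaces $F_{q'}$ and $F_{q''}$ are both ramified or both unramified, so $\cF=\cF_\Sigma\otimes\cF_q$, where $\cF_q$ is the module for these two points. The maps are $\iota_1:\cH_{\vec\lambda}\to\cF_\Sigma$ and $\iota_2:\cH_\nu\otimes\cH_{\nu^\dagger}\to\cF_q$.

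Decompose $F_{q'}$ and $F_{q''}$ into orthogonal lines, with the $j$-th lines of the same kind. Then $\cF_q=\bigotimes_j\cF_{q,j}$. Call a vector \emph{elementary} if, for some such decomposition, it has the form $\bigotimes_j\gamma_j$, where $\gamma_j$ is the image of $\gamma_{\Lambda_j}$ under an embedding of $\cH_{\Lambda_j}\otimes\cH_{\Lambda_j^\dagger}$ into a homogeneous part of $\cF_{q,j}$. The elementary vectors are permuted by the group $\wh H$ of the two points.

Choose $\Lambda_j\in P_1$ with $V_\nu\subset T=\bigotimes_jV_{\Lambda_j}$. The number of spin weights among them is odd exactly when $F_{q'}$ is ramified. So there is an elementary vector $\gamma$ with these weights. It is the canonical tensor of $T\otimes T^*$. Projection from $T\otimes T^*$ to $V_\nu\otimes V_{\nu^\dagger}$, followed by $\iota_2$, extends to a linear map of affine modules, defined on the submodule generated by $T\otimes T^*$. This map sends $\gamma$ to $\iota_2(\gamma_\nu)$. By Corollary \ref{dense}, $\iota_2(\gamma_\nu)$ is a linear combination of elementary vectors.

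It remains to show that $u\mapsto\Psi_F(\iota_1(u)\otimes\gamma)$ is a combination of product blocks on $\X_0$ whenever $\gamma$ is elementary. Approximate the two local orthogonal bases by rational sections of $F$, and apply the Gram--Schmidt process. This gives an orthogonal basis of rational sections arbitrarily close to the given bases at $q'$ and $q''$. An isometry close to $1$ carries the local lines to the rational ones, and it fixes $\gamma$ up to a scalar. So $\gamma$ is elementary for a decomposition of $F$ into rational lines.

By (P3), we may add points of weight $0$ until this decomposition $F=\bigoplus\kappa_j$ holds on the whole punctured curve. Then $\Psi_F=\bigotimes_j\Psi_{\kappa_j}$. By factorization at level one, $\Psi_{\kappa_j}(\,\cdot\otimes\gamma_j)$ is a level one block on $\X_0$ on each irreducible summand of its domain. Choose these summands homogeneous, so that the signs in the graded tensor product are constant on them. Our form is then a sum of product blocks.
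\end{proof}

In genus $0$ we also need a converse. The expansion used in its proof is that of \cite{BP}.

\begin{proposition}\label{unglue}
If $\mathrm S(0;\vec\lambda,\vec\mu)$ holds and $\cV^\dagger_{\vec\lambda,\nu}\ne0$ in genus $0$, then $\mathrm S(0;\nu^\dagger,\vec\mu)$ holds.
\end{proposition}

\begin{proof}
Let $\X_0$ be a union of two lines carrying $\vec\lambda$ and $\vec\mu$, with enough auxiliary points. By Lemma \ref{flat}, product blocks span the blocks of its smoothing over $\C((t))$. By sewing at level one, we may take them of the form
$$u\longmapsto\widetilde\Psi\Big(\iota(u)\otimes\bigotimes_j\widetilde\gamma_{\Lambda_j}\Big),$$
where $\widetilde\Psi$ is a tensor product of level one blocks on the normalization.

Decompose the graded module $\bigotimes_j\cH_{\Lambda_j}$ into irreducible modules, by embeddings $\iota_b$ of $\cH_{\nu_b}$ that raise the degree by $e_b\geq0$. Let $\iota^b$ be the dual embeddings. Then
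$$\bigotimes_j\widetilde\gamma_{\Lambda_j}=\sum_bt^{e_b}(\iota_b\otimes\iota^b)(\widetilde\gamma_{\nu_b}),$$
with finitely many terms for each exponent. So our block equals
$$\sum_bt^{e_b}s_{\nu_b}\big(\widetilde\Psi\circ(\iota\otimes\iota_b\otimes\iota^b)\big).$$
Each argument of $s_{\nu_b}$ is a combination of tensor products of product blocks on the two lines. Since $\bigoplus s_\nu$ is an isomorphism, such tensors span $\cV^\dagger_{\vec\lambda,\nu}\otimes\cV^\dagger_{\nu^\dagger,\vec\mu}$. The first factor is nonzero, so product blocks span the second.
\end{proof}

\section{Proof of Theorem \ref{span}}

\subsection{The minimal three point cases}

\begin{lemma}\label{minimal}
The statement $\mathrm S(0;\e_1,\mu,\nu^\dagger)$ holds for all $\mu,\nu\in P_n$. If $\nu=\mu\pm\e_i$, the space of blocks is nonzero.
\end{lemma}

\begin{proof}
The space embeds in $\operatorname{Hom}_\g(W\otimes V_\mu,V_\nu)$, which has dimension at most one. It vanishes unless $\nu-\mu=\pm\e_i$, or else $m$ is odd, $\nu=\mu$ and the last coordinate of $\mu$ is nonzero. For $m=3$ and $\mu=\nu=n\e_1$, it vanishes by the fusion rules of $\mathfrak{sl}_2$. In all remaining cases we construct a nonzero product block.

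The inequalities defining $P_n$ show that $(\mu,\nu)=(\mu'+\eta,\nu'+\eta)$ with $\eta\in P_{n-\ell}$, where $\ell$ and the unordered pair $\mu',\nu'\in P_\ell$ are as follows:
$$
\begin{array}{l|l|c}
\nu-\mu&\mu',\nu'&\ell\\ \hline
\pm\e_1&0,\ \e_1&1\\
\pm\e_i,\ 2\le i<m/2&\varpi_{i-1},\ \varpi_i&2\\
\pm\e_{m/2}\ (m\text{ even})&\text{the two spin weights in }P_1&1\\
0\ (m\text{ odd})&\text{the spin weight in }P_1\text{, twice}&1
\end{array}
$$
In each row there is a nonzero product block of level $\ell$ with weights $(\e_1,\mu',\nu'^\dagger)$. For $\ell=1$ it is given by the form on $W$ or by Clifford multiplication. For $\ell=2$, let $S$ be the full spin module. Multiply the level one blocks given by Clifford multiplication $W\otimes S\to S$ and by the identity of $S^*$. The result is left multiplication by $W$ on $\operatorname{End}(S)$. This is the sum of the wedge product and the contraction, so its components between $\bigwedge^{i-1}W$ and $\bigwedge^iW$ are nonzero in both directions.

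There is also a nonzero product block of level $n-\ell$ with weights $(0,\eta,\eta^\dagger)$. To get it, embed $V_\eta$ in a product of modules $V_{\Lambda_j}$, and restrict the product of their canonical pairings.

Finally, restrict the tensor product of these two blocks to the Cartan components. This is a product block with weights $(\e_1,\mu,\nu^\dagger)$. On the finite dimensional modules it is the product of two nonzero sections of line bundles on the cube of the flag variety. So it is nonzero.
\end{proof}

\subsection{The general case}
Lemma \ref{minimal}, Proposition \ref{glue} and Lemma \ref{flat} give $\mathrm S(0;\e_1,\dots,\e_1,\mu,\nu)$ for any positive number of weights $\e_1$, by induction on that number.

Every tensor weight $\lambda\in P_n$ is joined to $0$ by steps $\pm\e_i$ within $P_n$: repeatedly decrease the absolute value of the last nonzero coordinate. By Lemma \ref{minimal} and factorization, $\cV^\dagger_{\e_1,\dots,\e_1,\lambda^\dagger}\ne0$ for some number, at least two, of weights $\e_1$. Proposition \ref{unglue} now gives $\mathrm S(0;\lambda,\mu,\nu)$ for every tensor weight $\lambda$.

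A nonzero block has an even number of spin weights, so a nonzero three point block has a tensor weight. Hence $\mathrm S$ holds for all triples in genus $0$. Proposition \ref{glue} and Lemma \ref{flat} then give $\mathrm S(0;\vec\lambda)$ by induction on the number of points, and $\mathrm S(g;\vec\lambda)$ by induction on $g$. The assertion about Pfaffian blocks follows from Corollary \ref{prodpf}. \qed

\section{Proof of the duality theorems}\label{proofs}

We keep the notation of Section \ref{setup}. Let $\nu_p:G\to\Z/2$ be the order of the spinor norm at $p$. The common kernel $G^0$ of the $\nu_p$ is generated by root subgroups. The quotient $G/G^0=(\Z/2)^\Sigma$ is generated by the elements $\xi_p^{\e_1}$. Put $\Gamma_0=\Gamma\cap G^0$.

We use the uniformization theorem \cite{DS,BLS}. It says that every $\SO$-bundle is trivial on $C^\circ$, and that $\cM_{\SO(m)}$ is the quotient by $\Gamma$ of the product of the affine Grassmannians at the points of $\Sigma$. Since $\cM_{\SO(m)}$ has two components, the image of $\Gamma$ in $(\Z/2)^\Sigma$ is the subgroup of vectors with sum zero.

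A \emph{framed bundle} is an $\operatorname O(n)$-bundle $A$ on $C$ with isometries $A(\wh\cO_p)\simeq W'\otimes\wh\cO_p$ for $p\in\Sigma$. The framings make $\Psi_{A\otimes\kappa}$ a linear form on our fixed module $\cF$; we denote it by $\Psi^A$. The group $\Gamma$ preserves its Lagrangian, so $\Psi^A\circ\gamma=\chi_A(\gamma)\Psi^A$ for a character $\chi_A$. For $h\in\wh H$, the form $\Psi^A\circ h$ is a multiple of $\Psi^{A'}$, where $A'$ is obtained by regluing $A$ at $\Sigma$.

\subsection{Proof of Theorem \ref{duality}}
As $G/G^0$ is finite, $\cK$ is a finite direct sum of irreducible $\gh_\Sigma$-modules $\cK_i$. Let $\phi$ be a $\Gamma$-invariant form on $\cK$. It is invariant under the exponentials of the root vectors in $\g(\X)$, and hence under $\g(\X)$. In particular, $\cK_\Gamma$ is finite dimensional.

By Theorem \ref{span}, $\phi|_{\cK_i}$ is a sum of Pfaffian blocks $\Psi_F\circ\iota$. By Proposition \ref{howe}, each $F_p$ is isometric to $W'\otimes\kappa_p$. After choosing isometries, we have $\Psi_F=\Psi^A$ for a framed bundle $A$. By Corollary \ref{dense}, the composite of the projection $\cK\to\cK_i$ with $\iota$ is induced by an element of $\C[\wh H]$. Therefore $\phi$ is a finite linear combination of restrictions $\Psi^A|_\cK$.

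Eigenvectors with distinct characters are linearly independent, and $\phi$ is invariant. So we may keep only the terms with $\chi_A=1$. By Lemma \ref{chars}, these have the form $\Psi_\kappa\circ x'$ with $x'\in\wh G'$. By \eqref{pair}, $\phi=B(\,\cdot\,,u')$ for some $u'\in\cK'$.

Thus $\cK'_{\Gamma'}\to(\cK_\Gamma)^*$ is surjective. Exchanging $m$ and $n$, so is $\cK_\Gamma\to(\cK'_{\Gamma'})^*$. Hence $B$ is perfect. \qed

\subsection{Proof of Theorem \ref{SD}}
Take $\Sigma=\{p\}$, let $\kappa$ be a theta characteristic, and let $v$ be the vacuum vector. Then $\cK=\cH_0\oplus\cH_{n\e_1}$. The map $x\mapsto\C xv$ sends the two components of the affine Grassmannian onto the highest weight orbits in the two summands. By the Borel--Weil theorem \cite[Chapter VIII]{Ku}, the sections of $\cO(1)$ on the Grassmannian form the dual space $\cK^*$.

We recall the description of Pfaffians in \cite[\S4.2]{BD}. For an orthogonal bundle $Q$ on $C$, consider the line in the spin module killed by $(Q\otimes\kappa)(\wh\cO_p)$, and the line of coinvariants of $(Q\otimes\kappa)(C^\circ)$. The Pfaffian line is the space of linear maps from the first line to the second, and the Pfaffian section is the natural map.

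Apply this to $Q=E\otimes W'$, where $E$ is an $\SO(m)$-bundle. It shows that $\cO(1)$, with our action of $\Gamma$, descends to $\cP_\kappa^n$. Hence $H^0(\cM_{\SO(m)},\cP^n_\kappa)=(\cK_\Gamma)^*$, and likewise for $\SO(n)$. Now apply it to the tensor product of the bundles defined by $x\in G$ and $x'\in G'$. The Pfaffian section becomes $\Psi_\kappa(xx'v)=B(xv,x'v)$, and Theorem \ref{duality} applies.

The identification of the pulled back line bundle with $\cP^n_\kappa\boxtimes\cP^m_\kappa$ can be rescaled on each of the four components of the product. This does not affect the result. Indeed, lift a constant reflection of $W'$ to an operator $\tau'$ fixing $v$. It acts on both summands of $\cK'_{\Gamma'}$, and multiplies $\Psi_\kappa$ by a sign $\epsilon'$. By Lemma \ref{signs}, the summand of $\cK_\Gamma$ with $\nu_p=a$ pairs only with the $(-1)^a\epsilon'$-eigenspace of $\tau'$. The same holds with $W$ and $W'$ exchanged. So $B$ is the direct sum of its four blocks. \qed

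\subsection{Proof of Theorem \ref{odd}}
Identify the modules $\cF$ for all theta characteristics by choosing local isometries. At a point with diagram $\lambda$, apply to the vacuum the modes of degree $-\frac12$ attached to $w_a\otimes w'_i$, for the boxes $(a,i)$ of $\lambda$. These vectors span an isotropic subspace of $W\otimes W'$ stable under both Borel subalgebras. So the result is a joint highest weight vector of weight $(\lambda,\lambda^T)$, as in \cite{H} and \cite[\S8.2]{M}. Let $v$ be the product of these vectors and of the vacuum at the last point.

The element $\xi_p^{\e_1}$ acts on weights by $\sigma$, which replaces $\lambda_1$ by $n-\lambda_1$. As $n$ is odd, $\sigma$ fixes no tensor weight. Hence $G/G^0$ permutes the irreducible summands of $\cK$ simply transitively. The group $\Gamma$ has two orbits on them, with stabilizer $\Gamma_0$. So $\cK_\Gamma$ is the space of $\Gamma_0$-coinvariants of
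$$\mathbb V=\cV_{\vec\lambda,0}\oplus\cV_{\vec\lambda,\sigma(0)},$$
for the action normalized by $\kappa$.

Fix $\kappa_0$ to normalize the action. The forms $\Psi_\kappa$ are eigenvectors of $\Gamma_0$, with characters $\chi_\kappa$. These characters are distinct. To see this, apply Lemma \ref{chars} to $A=W'\otimes\eta$ with $\eta^2\simeq\cO$, whose determinant is $\eta$.

As in the proof of Theorem \ref{duality}, $\mathbb V^*$ is spanned by restrictions of forms $\Psi^A$. Since $n$ is odd, $A\otimes\det A$ has trivial determinant, so it is trivial on $C^\circ$. Hence $\Psi^A=\Psi_\kappa\circ h$, with $\kappa=\kappa_0\otimes\det A$ and $h\in\wh H$. As $h$ commutes with $\Gamma_0$, we obtain $\mathbb V=\bigoplus_\kappa\mathbb V^\kappa$, where $\mathbb V^\kappa$ is the $\chi_\kappa$-eigenspace. In the same way, $\mathbb V'=\bigoplus_\kappa\mathbb V'^\kappa$ for $\so(n)$.

By Theorem \ref{duality}, $\Psi_\kappa$ pairs $\mathbb V^\kappa$ and $\mathbb V'^\kappa$ perfectly. It vanishes on all other summands. So $\sum_\kappa\Psi_\kappa$ is a perfect pairing of $\mathbb V$ with $\mathbb V'$. \qed

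\section{Key lemmas}

We use the notation introduced at the start of Section \ref{proofs}. The proofs below do not depend on Theorem \ref{span}.

\begin{lemma}\label{signs}
For $x\in\wh G$ and $h\in\wh H$,
$$xh=(-1)^{|x||h|}\prod_p\det(h_p)^{\nu_p(x)}\;hx .$$
In particular, $\wh G$ and $\wh G'$ supercommute.
\end{lemma}

\begin{proof}
The commutator of $x$ and $h$ is a scalar. Both it and the stated factor are multiplicative in each variable. Both are trivial if $x$ lies over $G^0$, since $x$ is then a scalar times a product of exponentials from $\gh_\Sigma$. The same holds for the corresponding subgroup of $G'$. So we may take $x=\xi_p^{\e_1}$, and $h$ either $\xi_q^{\e_1'}$ or a constant reflection at a point $q$.

For a hyperbolic plane in $W\otimes W'\otimes\kappa_p$, call a lift of $\operatorname{diag}(\xi_p,\xi_p^{-1})$ a \emph{shift}. A shift changes the charge by one, so it is odd. Lifts of isometries supported on orthogonal subspaces supercommute.

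If $h=\xi_q^{\e'_1}$, then up to scalars $x=\prod s_\alpha^{a_\alpha}$ and $h=\prod s_\alpha^{b_\alpha}$, where the $s_\alpha$ are shifts of mutually orthogonal planes. The commutator is $(-1)^{|x||h|+\sum a_\alpha b_\alpha}$. Common planes occur only if $p=q$. They are the two planes containing $w_1\otimes w'_{1}$ and $w_1\otimes w'_{-1}$, and they contribute $1-1=0$ to the sum.

Now let $h$ be the reflection in the first vector of an orthonormal basis $e_i$ of $W'$. Then $x$ is the product of the shifts of the planes $\langle w_1,w_{-1}\rangle\otimes e_i\otimes\kappa_p$. The isometry $h$ is trivial on all these planes, except that it is $-1$ on the first one when $p=q$. The lift of $-1$ on a plane is its parity operator. This is even and anticommutes with the shift, which gives the factor $-1$.
\end{proof}

\begin{lemma}\label{chars}
Let $A$ be a framed bundle. If $\chi_A$ is trivial on $\Gamma_0$, then $\det A\simeq\cO_C$. If $\chi_A$ is trivial on $\Gamma$, then $\Psi^A=\Psi_\kappa\circ x'$ for some $x'\in\wh G'$.
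\end{lemma}

\begin{proof}
By Lemma \ref{signs}, changing the framing at $p$ by a reflection multiplies $\chi_A$ by $(-1)^{\nu_p}$. These characters generate the dual of $\Gamma/\Gamma_0$. So for both assertions we may assume that $\chi_A=1$.

Let $E$ be an $\SO(m)$-bundle on $C$, trivialized on the formal discs at $\Sigma$. The two Lagrangians $(E\otimes A\otimes\kappa)(C^\circ)$ and $(E\otimes W'\otimes\kappa)(C^\circ)$ of $\mathbb W$ each annihilate a line of forms on $\cF$. The ratio $\mathcal N(E)$ of these lines does not depend on the trivializations, because the scalar ambiguity of a lift cancels. This defines a line bundle $\mathcal N$ on $\cM_{\SO(m)}$.

If $E$ is also trivialized on $C^\circ$, with transition element $x\in G$, then the ratio of $\Psi^A\circ\hat x$ and $\Psi_\kappa\circ\hat x$ is a basis of $\mathcal N(E)$. Changing the trivialization by $\gamma\in\Gamma$ multiplies this basis by $\chi_A(\gamma)=1$. By uniformization, $\mathcal N$ is trivial.

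Now take $E=L\oplus L^{-1}\oplus\cO^{m-2}$, with $L$ in a Poincar\'e family over $\operatorname{Pic}^0(C)$. Extend $\kappa$ to a line bundle $\bar\kappa$ on $C$. The factor of $\cF$ belonging to $L\oplus L^{-1}$ is a semi-infinite wedge space, in which the lines above are determinants of cohomology. The other factor does not depend on $L$. Up to inversion and a constant line, $\mathcal N$ therefore pulls back to
$$\det R\Gamma(L\otimes A\otimes\bar\kappa)\otimes\det R\Gamma(L\otimes\bar\kappa)^{-n}
\simeq\det R\Gamma(L\otimes\bar\kappa\otimes\det A)\otimes\det R\Gamma(L\otimes\bar\kappa)^{-1}.$$
The isomorphism holds because the determinant of cohomology depends only on the class of $A$ in $K$-theory, that is, on its rank and determinant. The line bundle $\det R\Gamma(L\otimes\bar\kappa)^{-1}$ defines a principal polarization, so no nonzero translation preserves it. Hence $\det A\simeq\cO_C$.

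It follows that $A$ is trivial on $C^\circ$, so $\Psi^A=\Psi_\kappa\circ h$ for some $h\in\wh H$. Elements of $\Gamma$ are even, so Lemma \ref{signs} gives $\chi_A(\gamma)=\prod_p\det(h_p)^{\nu_p(\gamma)}$. The vectors $(\nu_p(\gamma))_p$ run through all vectors with sum zero. Since $\chi_A=1$, the sign $\det(h_p)$ does not depend on $p$. If it is $-1$, change the trivialization on $C^\circ$ by a constant reflection. Then $h\in\wh G'$.
\end{proof}

\end{document}
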